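\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ht}{\mathbf H^2}
\newcommand{\X}{\mathcal X}
\newcommand{\V}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainA}{Theorem A}
\newtheorem*{mainB}{Theorem B}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem*{defin}{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Action of the Mapping Class Group]
{Dynamics of the Mapping Class Group on the
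$\PGL(2,\R)$-Characters of a Closed Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be the fundamental group of a closed oriented surface of genus
$g\ge2$. The space $\Hom(\pi,\PGL(2,\R))/\PGL(2,\R)$ has $2^{2g+1}+2g-3$
components. On all but $2g-1$ of them, some element of $\pi$ reverses the
orientation of the hyperbolic plane. We prove the analogue of Goldman's
ergodicity conjecture for all these components when $g\ge3$: their union
splits into exactly two ergodic components for the mapping class group,
distinguished by the second Stiefel--Whitney class. Every faithful
representation in these components with no parabolic simple closed curve has
a dense orbit in its class.

The main step answers Bowditch's question for the same components, in every
genus $g\ge2$: each of their representations sends some essential simple
closed curve to an isometry of translation length zero.
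\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\ge2$ with fundamental group
$\pi$, and let $G=\PGL(2,\R)$ be the full isometry group of the hyperbolic
plane $\Ht$. The mapping class group $\Gamma$ of $S$ acts on
$\Hom(\pi,G)/G$. A representation $\rho$ has two Stiefel--Whitney classes. The
class $w_1(\rho)\in H^1(S,\Z/2)$ records which loops reverse the orientation
of $\Ht$. The sign $w_2(\rho)=\pm1$ is the obstruction to lifting $\rho$ to
the group $\SL_\pm(2,\R)$ of matrices of determinant $\pm1$. We call $\rho$
\emph{twisted} if $w_1(\rho)\ne0$.

By a theorem of Xia~\cite{Xia}, the twisted representations form
$2(2^{2g}-1)$ components, one for each value of $(w_1,w_2)$. Let $\X^\eps$ be
the space of conjugacy classes of non-elementary twisted representations with
$w_2=\eps$. It is a symplectic manifold~\cite{Symp}, and $\Gamma$ preserves
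its volume. By a \emph{simple curve} we always mean an essential simple
closed curve on $S$.

\begin{mainA}
Let $g\ge3$ and $\eps=\pm1$.
\begin{itemize}
\item The group $\Gamma$ acts ergodically on $\X^\eps$.
\item If $[\rho]\in\X^\eps$ is faithful and sends no simple curve to a
parabolic element, then its $\Gamma$-orbit is dense in $\X^\eps$.
\end{itemize}
\end{mainA}

In particular, the stabilizer of each twisted component acts ergodically on
that component. Theorem~A rests on the following statement, which has no
exceptional set.

\begin{mainB}
Let $g\ge2$. Every twisted representation $\rho:\pi\to G$ sends some simple
curve to an isometry of translation length zero.
\end{mainB}

The dynamics of twisted characters was introduced by Goldman and
Stantchev~\cite{GS} for the one-holed torus, and that case was developed
further in~\cite{GMST}. There the ergodic region coexists with open sets on
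which the action is proper, coming from hyperbolic structures on
non-orientable surfaces. Theorem~A shows that no such sets survive on a closed
surface of genus at least three.

For representations in $\PSL(2,\R)$, ergodicity on the non-Fuchsian components
is a conjecture of Goldman~\cite{Survey}, and the counterpart of Theorem~B is
a question of Bowditch~\cite[Question~C]{Bowditch}. March\'e and
Wolff~\cite{MW} treated genus two and reduced the conjecture to the question.
Recently Lin~\cite{Lin} settled both for Euler number zero and $g\ge3$, and
Wan~\cite{Wan} proved ergodicity for Euler numbers $0<|e|\le g-1$. These
results do not cover any twisted component. A twisted representation becomes
one of Euler number zero on a double cover of $S$, but a simple curve on the
cover need not project to a simple curve on $S$.

The plan of the proof of Theorem~B is taken from Lin~\cite{Lin}: choose an
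equivariant map of almost least area, reduce the number of curves along which
it folds, and push a remaining fold until the area falls below its infimum.
We carry it out differently. We allow arbitrary subsurfaces with small image,
called \emph{defects}, and use a single operation, which discards a
neighborhood of a defect and rebuilds it. In the twisted case this leaves a
new kind of defect besides folds, the \emph{twisted handle}, which we move
along the axis of a glide reflection. The deduction of Theorem~A follows the
method of twist flows of Goldman--Xia~\cite{GX} and
March\'e--Wolff~\cite{MW}.

We do not determine the ergodic components in genus two, which is exceptional
already for $\PSL(2,\R)$~\cite{MW}. Nor do we classify all orbit closures.

\begin{conjecture}
For $g\ge3$, every $[\rho]\in\X^\eps$ with dense image in $G$ has a dense
$\Gamma$-orbit in $\X^\eps$.
\end{conjecture}

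\section{Background and Motivation}

\subsection{Twisted Characters}
Write $G_0=\PSL(2,\R)$ and $G_1=G\setminus G_0$. A loop is \emph{even} or
\emph{odd} according as its holonomy lies in $G_0$ or in $G_1$. We use
standard presentations
\[
\pi=\langle a_1,b_1,\dots,a_g,b_g\mid [a_1,b_1]\cdots[a_g,b_g]\rangle,
\qquad [a,b]=aba^{-1}b^{-1}.
\]
When the generators are lifted to $\SL_\pm(2,\R)$, the product of commutators
equals $w_2(\rho)I$. Traces are computed with such lifts, chosen locally.

The commutator map to $\SL(2,\R)$ is a submersion at each pair of
non-commuting matrices, since no nonzero traceless matrix commutes with both.
Non-commuting elements of $\pi$ generate a free group. Under a faithful
representation they therefore have no common eigenvector in $\C^2$ and no
common fixed point in $\Ht\cup\partial\Ht$.

Call $\rho$ \emph{typical} if it is faithful and sends no simple curve to a
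parabolic element.

\begin{lemma}\label{L:typical}
Almost every character in $\X^\eps$ is typical.
\end{lemma}

\begin{proof}
Near a non-elementary representation, $\Hom(\pi,\PSL(2,\C))$ is the
complexification of $\Hom(\pi,G)$. Faithful representations are dense in the
former, by DeBlois--Kent~\cite{DK}. So for $\gamma\ne1$ the analytic set
$\{\rho(\gamma)=1\}$ has empty interior and is null.

In a suitable presentation, a simple curve is $a_1$ or
$[a_1,b_1]\cdots[a_j,b_j]$ with $j<g$. Near a faithful representation the
first $2g-2$ generators can be varied freely. Hence the trace of the curve is
not locally constant, and the curve is parabolic only on a null set.
\end{proof}

\subsection{Twist Flows}\label{SS:flows}
We use two results of Goldman~\cite{Flows}. First, the Hamiltonian vector
field $X_c$ of the trace of an even simple curve $c$ generates the twist flow
along $c$. Where $\rho(c)$ is elliptic, its orbits are those of a Hamiltonian
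circle action, and the Dehn twist about $c$ rotates each circle by the
rotation angle of $\rho(c)$. It follows that:
\begin{itemize}
\item a bounded $\Gamma$-invariant measurable function $F$ satisfies $X_cF=0$,
as a distribution, on the open set where $\rho(c)$ is elliptic;
\item a closed $\Gamma$-invariant set containing a point where $\rho(c)$ is
elliptic of infinite order contains the $c$-circle through that point.
\end{itemize}
Second, if even simple curves $c,c'$ meet once, then $\{\tr c,\tr c'\}$ is a
nonzero constant multiple of $\tr c''-\frac12\tr c\,\tr c'$, where $c''$ is
either resolution of the crossing.

\subsection{Goldman's Result on the One-Holed Torus}

\begin{thm}[Goldman {\cite[\S5]{Torus}}]\label{T:torus}
Let $A,B\in\SL(2,\R)$ satisfy $2<\tr[A,B]<18$. Then some primitive word in
$A,B$ has trace in $[-2,2]$.
\end{thm}

Thus a one-holed torus whose generators are both close to the identity
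contains a non-hyperbolic simple curve, possibly its boundary. There is no
such conclusion when one generator is close to a reflection: Klein bottles
with a cone angle close to $2\pi$ give counterexamples~\cite{GMST}. This is
why twisted handles appear below.

\subsection{Level Curves and Half-Cylinders}
Let $A\in G_0$ be hyperbolic with translation length $\ell$, and let the
\emph{height} $h$ be the signed distance to its axis. The \emph{level curves}
of $A$ are those of $h$, oriented in the direction of translation. In the
cylinder $\Ht/\langle A\rangle$, the level $h$ has length $\ell\cosh h$, which
we call its \emph{width}. The area between two levels is
$\ell\,|\sinh h-\sinh h'|$. A \emph{half-cylinder} is the part of
$\Ht/\langle A\rangle$ on one side of a level curve. It may contain the closed
geodesic.

For $p\in\Ht$, the \emph{chord line} of $A$ at $p$ is the broken geodesic
through the points $A^jp$. It is a graph over the axis, so each of its sides
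ends in a half-cylinder. The Hessian of $h$ has norm less than $1$, which
gives the following.

\begin{lemma}\label{L:chord}
Let $A_n\to I$ be hyperbolic, let $p_n$ be bounded, and let
$d(p_n,q_n)\to0$. Then the direction of the chord $[q_n,A_nq_n]$ differs by
$o(1)$ from that of the level curve of $A_n$ at $p_n$.\qed
\end{lemma}

\section{Branched Structures with Defects}\label{S:defects}

In this section and the next we suppose, for a contradiction, that $\rho$ is
twisted and that
\begin{equation}\tag{H}
\text{every simple curve has positive translation length.}
\end{equation}
Even simple curves are then hyperbolic, and odd ones are glide reflections.
Since $[a_1,b_1]$ is hyperbolic, $\rho$ fixes no point of $\partial\Ht$. Let
$\mathcal A$ be the infimum of the unsigned area
$\int_S|\operatorname{Jac}f|$ over all Lipschitz $\rho$-equivariant maps
$f:\widetilde S\to\Ht$.

\subsection{Defects and Small Subsurfaces}
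A \emph{branched immersion} is a map locally equivalent to $z\mapsto z^m$ with
$m\ge1$. Immersed polygons of a common orientation, glued along edges to form
a surface, define a branched immersion.

\begin{defin}
A \emph{structure with $k$ defects} is a Lipschitz $\rho$-equivariant map $f$
together with disjoint compact connected subsurfaces $D_1,\dots,D_k$ of $S$,
such that:
\begin{itemize}
\item each boundary curve of a $D_i$ is an even simple curve, and its lifts
are mapped homeomorphically onto level curves of their holonomies;
\item over the closure $W$ of $S\setminus\bigcup D_i$, the map $f$ is a
branched immersion with no branch point on $\partial W$.
\end{itemize}
\end{defin}

The surface $W$ inherits a hyperbolic cone metric. If $B$ is the total
branching order, the Gauss--Bonnet formula gives
\begin{equation}\label{E:GB}
\bigl|\Area(W)+2\pi\chi(W)+2\pi B\bigr|\le\operatorname{length}(\partial W),
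\qquad \chi(W)\ge\chi(S).
\end{equation}
The orientation of $f$ is constant on each component of the preimage of $W$.
So all loops in $W$ are even, and therefore $k\ge1$.

We work with sequences indexed by $n$. We often omit the index, and we pass to
subsequences freely. A \emph{skeleton} of a subsurface $D$ is an embedded
graph which contains $\partial D$ and cuts $D$ into disks. A sequence
$(D_n,f_n)$ is \emph{small} if the $D_n$ have skeleta with boundedly many
edges whose total $f_n$-length tends to $0$.

Along a subsequence the skeleta have one combinatorial type, and we identify
all the $D_n$. We can then speak of \emph{fixed} loops and subsurfaces in $D$.
Compose $f_n$ with an isometry so that a lift of a base vertex goes to a point
$x\in\Ht$ independent of $n$. The holonomy of each fixed loop then moves $x$
by $o(1)$. If the loop is an even simple curve, its holonomy tends to $I$,
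because ellipticity is an open condition.

\begin{lemma}\label{L:genus}
A small subsurface with even boundary curves either is planar, or has genus
one and contains an odd loop.
\end{lemma}

\begin{proof}
Otherwise it contains a fixed one-holed torus on which $w_1$ vanishes. The
generators of this torus tend to $I$. By Theorem~\ref{T:torus}, this
contradicts (H).
\end{proof}

If the defects of a structure have skeleta of total length $s\le1$, coning off
the complementary disks gives
\begin{equation}\label{E:fill}
\mathcal A\le\Area(W)+Cs^2.
\end{equation}

\begin{defin}
A sequence of structures with $k$ defects is \emph{admissible} if all its
defects are small and $\Area(W_n)\to\mathcal A$.
\end{defin}

By \eqref{E:GB}, the branching order is bounded along an admissible sequence.

\subsection{Filling a Hole}

\begin{lemma}\label{L:hole}
Let $A_n\to I$ be hyperbolic, let $p_n$ be bounded, and let $c_n:\R\to\Ht$ be
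piecewise smooth with $c_n(u+1)=A_nc_n(u)$. Suppose that on $[0,2]$ the
distance from $c_n$ to $p_n$ stays in a compact subset of $(0,\infty)$, and
that the angle of $c_n$ about $p_n$ increases strictly, by $2\pi m+o(1)$ per
period, with $m\ge1$.

Then $c_n$ bounds on its left an equivariant branched annulus which ends in
the left side of the chord line of $A_n$ at $p_n$. The part between $c_n$ and
the chord line has the area of the cone from $p_n$ over a period of $c_n$, up
to $o(1)$.
\end{lemma}

\begin{proof}
Choose $u\in[0,1]$ so that, with $y=c(u)$, the point $Ay$ lies strictly to the
right of the geodesic from $p$ to $Ap$. The cone from $p$ over $c([u,u+1])$
and the triangle $(p,Ay,Ap)$ are both positively oriented. Glue them along
$[p,Ay]$, and glue $[p,y]$ to $[Ap,Ay]$ by $A$. The result is an annulus
bounded by $c$ and $[p,Ap]$. Attach the left side of the chord line.
\end{proof}

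\subsection{Existence of Admissible Sequences}
The use of harmonic maps in the next proof follows~\cite{Lin}.

\begin{prop}\label{P:exist}
There is an admissible sequence.
\end{prop}

\begin{proof}
Let $f$ be smooth and equivariant, and let $g_0$ be a metric on $S$. With
respect to the metric $f^*g_{\Ht}+\eta g_0$, the energy $\frac12\int|df|^2$ is
at most the area of that metric, which tends to the area of $f$ as $\eta\to0$.
Energy always bounds area. So $\mathcal A$ is also the infimum of the energy
over all maps and conformal structures.

By the theorem of Corlette and Donaldson~\cite{Corlette,Donaldson}, there are
hyperbolic metrics on $S$ and equivariant harmonic maps $f_n$ whose energies
tend to $\mathcal A$. Then
\[
\operatorname{Energy}(f_n)-\Area(f_n)
=2\int\min\bigl(|\partial f_n|^2,|\bar\partial f_n|^2\bigr)\longrightarrow0 ,
\]
and by Cauchy--Schwarz the Hopf differentials tend to $0$ in $L^1$.

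After changes of marking, there is a multicurve $\mathcal C$, possibly empty,
off which the metrics converge to a complete metric of finite area. Let
$\Sigma$ be a component of $S\setminus\mathcal C$. By the interior gradient
estimate for harmonic maps, after composition with isometries the $f_n$
converge smoothly on compact subsets of $\widetilde\Sigma$ to an equivariant
weakly conformal harmonic map $f_\Sigma$. Up to a reflection, $f_\Sigma$ is
holomorphic. By Fatou's lemma, the areas of the $f_\Sigma$ sum to at most
$\mathcal A$.

\emph{Nonconstant limits.} Here all loops in $\Sigma$ are even. By the Schwarz
lemma, the limit holonomy $P$ around a puncture has translation length zero.
As a limit of hyperbolic elements, it is parabolic or trivial.

If $P$ is parabolic, $f_\Sigma$ induces a holomorphic map from a punctured
disk to the punctured disk $\Ht/\langle P\rangle$ which is an isomorphism on
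fundamental groups. It extends with a simple zero. So for small $\eta$, some
curve around the puncture maps diffeomorphically to a horocycle of length
$\eta$. If $P=I$, then $f_\Sigma$ extends over the puncture, and some curve
around it covers a circle of radius $\eta$.

These curves bound a compact part $\Sigma_\eta$ of $\Sigma$. Using a cutoff,
replace $f_n$ by $f_\Sigma$ near the finitely many branch points in a
fundamental domain. For large $n$ this gives a branched immersion over
$\Sigma_\eta$. At a parabolic end, move the boundary curve slightly so that it
maps to a level curve. At a trivial end, apply Lemma~\ref{L:hole} and cut
along a level curve just beyond the chord line. Now let $\eta\to0$ slowly. We
obtain branched pieces of total area at most $\mathcal A+o(1)$, bounded by
level curves of width $o(1)$.

\emph{Constant limits.} Here a compact core of $\Sigma$ is small. An odd curve
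$\gamma\subset\mathcal C$ has such a core on each side. Lift an arc crossing
$\gamma$ from one core to the other, and let $p,p'$ be the images of its ends.
The glide reflection $\rho(\gamma)$ moves both points by $o(1)$. So both are
$o(1)$-close to its axis, and its translation length, which is positive, is
$o(1)$. Hence some power of $\rho(\gamma)$ brings $p'$ within $o(1)$ of $p$.
Twist the arc accordingly and map it to a geodesic segment.

In this way the cores and the annuli around the odd curves of $\mathcal C$
form small subsurfaces with even boundary curves. After adding small collars,
their boundary curves map to level curves. These subsurfaces are defects.

\emph{Gluing.} On the two sides of an even curve of $\mathcal C$ we now have
level curves of width $o(1)$, which we may take distinct. Map the annulus
between them homeomorphically onto the region between the two levels. Its area
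is $o(1)$. Thicken each curve where such an annulus meets a branched piece to
an annular defect, on which $f$ is constant in the transverse direction.

All defects are small and $\Area(W)\le\mathcal A+o(1)$. The reverse inequality
is \eqref{E:fill}.
\end{proof}

\section{Classification of Defects and the Reduction of Area}

We show that when the number of defects is minimal, a defect can be given one
of two standard forms. In both forms it can be pushed so as to lower the area.

\subsection{The Neighborhood of a Defect}
Fix an admissible sequence and a defect $D_1$. By Lemma~\ref{L:genus},
$D_1\ne S$. Take the base point on $\partial D_1$, with image $x$.

\begin{prop}\label{P:nbhd}
Along a subsequence there are $\delta>0$ and compact connected subsurfaces
$N\supset D_1$ with the following properties.
\begin{enumerate}
\item The boundary curves of $N$, called its \emph{legs}, are essential and
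lie in the interior of $W$. The surface $N$ is obtained by attaching collars
to a small subsurface, whose skeleton contains the skeleta of the defects in
$N$.
\item The structure outside $N$ extends across each leg by a branched annulus
which ends in a half-cylinder. The lift of this half-cylinder determined by
any fixed path from the base point contains the ball $B(x,2\delta)$, and its
boundary passes within distance $1$ of $x$.
\item The area of $N\cap W$, plus the area of these annuli outside their
half-cylinders, is less than $1$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $Z\subset W$ be the union of $\partial W$ and the branch points, and let
$d$ be the distance to $Z$ in $W$. Let $s=s_n\to0$ bound the total length of
the skeleta. A \emph{segment} from $y\in W$ means a shortest path from $y$ to
$Z$. Segments are smooth geodesics and do not cross each other. Constants
below do not depend on $n$.

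\emph{Step 1: a gap in the scales.} Call $y$ \emph{bad} if two segments from
$y$ make an angle of at least $1/100$. Together they form an arc from $Z$ to
$Z$. The distance $L(y)$ between the images of the ends of a lift of this arc
satisfies
\[
d(y)/C\le L(y)\le2d(y).
\]
The arcs of distinct bad points have disjoint interiors, and $(W,Z)$ has
bounded topology. So these arcs fall into boundedly many isotopy classes. Two
isotopic arcs cobound a strip whose other sides are points or subarcs of
$\partial W$, so their values of $L$ differ by at most $2s$. An inessential
arc has $L\le s$.

Hence the values of $d$ at bad points lie in boundedly many intervals
$[L_j/2-s,\,C(L_j+2s)]$. Pass to a subsequence along which each $L_j$
converges in $[0,\infty]$. We find a constant $t>0$ and numbers $r=r_n\to0$,
with $r\ge s$, such that no point of $\{r\le d\le t\}$ is bad. We may take $t$
as small as we wish.

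On this region $d$ is locally a minimum of finitely many analytic functions
with nearly equal unit gradients. So the region is a union of annuli, foliated
by the piecewise smooth level curves of $d$. The normal exponential map of $Z$
shows that $\{d=\tau\}$ has length at most $C\tau$ for $r\le\tau\le t$, and
that $\{d\le t\}$ has area at most $Ct^2$.

\emph{Step 2: the small subsurface.} We claim that no circle of $\{d=r\}$
bounds a disk in $S$ on the side where $d$ increases. Such a disk contains no
defect, so $f$ is an open map on its interior. Its image therefore has
diameter $O(r)$, like the image of its boundary. But the disk contains a
geodesic of length $t-r$, a contradiction.

It follows that $\chi(\{d\le r\})\ge\chi(W)$. The set $\{d\le r\}$ has
boundedly many components, since each meets $Z$. So each component has bounded
topology. Its boundary length is $O(r)$. Its intrinsic diameter is also
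$O(r)$, since it is covered by boundedly many connected sets of diameter at
most $2r+s$. It can thus be cut into disks by boundedly many arcs made of
shortest paths, and it is small.

Let $N^0$ and $N$ be the components containing $D_1$ of
$\bigcup D_i\cup\{d\le r\}$ and of $\bigcup D_i\cup\{d\le t/2\}$. Then $N^0$
is small, and $N$ is $N^0$ with collars attached. A leg bounds no disk on its
outer side, by the claim. It bounds none on its inner side, which contains
$\partial D_1$. This proves (1).

\emph{Step 3: the legs.} Put $\delta=t/20$. Let $c$ be a leg, and let $c^0$ be
the corresponding boundary curve of $N^0$. Lift them using a fixed path. Their
holonomy $A$ is hyperbolic and tends to $I$. Segments do not cross, so those
starting on two suitable consecutive periods of the lift of $c$ meet the lift
of $c^0$ within boundedly many periods of the end of the path. Their endpoints
are therefore mapped within $o(1)$ of $x$.

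Thus, on these periods, $f(c)$ is at distance $t/2+o(1)$ from $x$, and every
segment points toward $x$ up to an angle $o(1)$. Each smooth arc of $c$ is
perpendicular to segments, and $N$ lies on one side of $c$. Hence $f(c)$ turns
strictly monotonically about every point within $3\delta$ of $x$. After a
reflection, we may assume that it turns counterclockwise. Its length per
period is bounded and $A\to I$, so its angle per period tends to $2\pi m$ for
some integer $m\ge0$.

If $m\ge1$, let $p$ be the point at distance $3\delta$ from $x$,
perpendicularly to the right of the level curve of $A$ through $x$.
Lemma~\ref{L:hole} gives the extension. Its area outside the half-cylinder is
at most $Ct^2$.

If $m=0$, then $c$ has length $o(1)$. Choose $y\in c$, and replace $c$ by the
shortest non-contractible loop at $y$ in its annulus. This is a simple
geodesic loop of length $o(1)$. It is within $o(1)$ of being perpendicular to
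the segments, since otherwise $d$ would be strictly monotone along it. By
Lemma~\ref{L:chord}, the heights of $x$ and $f(y)$ differ by $t/2+o(1)$, and
$x$ lies on the side where $d$ decreases. Attach that side of the chord line
at $f(y)$.

This proves (2), because changing the fixed path moves $x$ by $o(1)$.
Property (3) holds once $t$ is small enough.
\end{proof}

\subsection{Joining Half-Cylinders}

\begin{lemma}\label{L:join}
Let $A,B\to I$ be such that $A$, $B$ and $AB$ are hyperbolic, and let $p$ be
bounded. Consider half-cylinders for $A$ and for $B$, each to the left of its
boundary. Suppose that their lifts contain the ball about $p$ of radius
$10\,(d(p,Ap)+d(p,Bp))$. Then, after truncation, they can be joined by a
branched pair of pants to a half-cylinder for $AB$, lying to the left of a
level curve which passes within $o(1)$ of $p$.
\end{lemma}

\begin{proof}
Cut both half-cylinders along their chord lines at $p$, keep the parts on the
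right, and identify the two vertices. The new boundary develops to the
periodic path $p,\,Ap,\,ABp,\,ABAp,\dots$, and we must fill in its left side.
At a left turn of such a path we may attach the triangle spanned by the two
adjacent edges, which replaces them by the third edge. It suffices to reach a
graph over the axis of $AB$, for example a chord line.

Let $u,v,z$ be the limit directions of $[p,Ap]$, $[p,Bp]$ and $[p,ABp]$.

If $u\ne\pm v$, one of the two corners is a left turn, and one triangle gives
a chord line.

If $u=v$, then $z=u$, and the path is already a graph by Lemma~\ref{L:chord}.

If $u=-v$, first remove a triangle $(Ap,q,ABp)$ from the part to the right of
$[Ap,ABp]$. Give it fixed acute base angles, chosen so that the limit
direction $e$ of $[q,ABp]$ is not $\pm z$. The path now turns left at $Ap$.
Attaching $(p,Ap,q)$ gives the path $p,\,q,\,ABp,\,ABq,\dots$. By
Lemma~\ref{L:chord}, the chord $[q,ABq]$ also has limit direction $z$. So this
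path turns left at $q$ if $\det(z,e)>0$, and at $ABp$ if $\det(z,e)<0$. One
more triangle gives a chord line.
\end{proof}

Let $P\subset N$ be a fixed planar subsurface with even boundary curves, and
choose a lift of $P$. Each leg in $\partial P$ has a \emph{sign}, according as
$f$ preserves or reverses orientation just outside it. The sign is well
defined, since all loops in $P$ are even.

\begin{cor}\label{C:planar}
Suppose that $\partial P$ consists of a simple curve $\beta$ and of $m\ge1$
legs of the same sign. Let $p$ be a sequence of points within $\delta$ of $x$.
Then the structure outside these legs extends over $P$ as a branched
immersion. At $\beta$ it ends in a half-cylinder whose boundary passes within
$o(1)$ of $p$.
\end{cor}

\begin{proof}
After a reflection the sign is positive. Choose fixed generators
$c_1,\dots,c_m$ of $\pi_1(P)$ around the legs, with $P$ on their left, such
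that each $c_1\cdots c_j$ is simple and $c_1\cdots c_m=\beta$. These curves
are essential, because there are essential curves on both of their sides. So
their holonomies are hyperbolic and tend to $I$.

Join the half-cylinders of Proposition~\ref{P:nbhd} one at a time by
Lemma~\ref{L:join}. Before each step, move $p$ by $o(1)$ into the
half-cylinder just produced, so that the lemma applies again. The pairs of
pants assemble to a surface with the topology and holonomy of $P$.
\end{proof}

We may cut this half-cylinder along any of its level curves and map $\beta$
there. If that curve stays at bounded distance from $x$, the area added beyond
that in Proposition~\ref{P:nbhd}(3) is $o(1)$.

\subsection{Folds and Twisted Handles}

\begin{defin}
A defect is a \emph{fold} if it is an annulus whose two boundary curves map to
the same level curve, with $W$ on the same side of it at both. A defect is a
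\emph{twisted handle} if it is a one-holed torus containing an odd loop.
\end{defin}

From now on, $k\ge1$ is the least number of defects of an admissible sequence.

\begin{prop}\label{P:classify}
For an admissible sequence with $k$ defects, $N$ contains no defect other than
$D_1$. Moreover, there is an admissible sequence with $k$ defects, one of
which is
\begin{description}
\item[F] a fold, if $N$ is planar;
\item[T] a twisted handle, if $N$ is not planar.
\end{description}
\end{prop}

\begin{proof}
We discard $f$ on $N$ and rebuild it.

Suppose that $N$ is planar. It has at least two legs, since they are
essential. Choose a fixed curve $\beta$ dividing the legs into two nonempty
groups, each of constant sign. Apply Corollary~\ref{C:planar} on both sides,
choosing the points $p$ so that both half-cylinders contain $x$. Cut them
along the level curve through $x$. If the two signs agree, the pieces lie on
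opposite sides of this curve and fit together with no defect. If the signs
differ, the pieces form a fold.

Otherwise $N$ has genus one and contains an odd loop, by Lemma~\ref{L:genus}.
Choose a fixed one-holed torus $T\subset N$; it contains an odd loop. Sliding
one leg around an odd loop changes the choice of $T$. This reverses the sign
of that leg in $N\setminus T$ and preserves the other signs. So we can choose
$T$ so that all legs have the same sign. Apply Corollary~\ref{C:planar} to
$N\setminus T$, cut along the level curve through $x$, and map the generators
of $T$ to geodesic segments from $x$. Then $T$ is a small twisted handle.

In each case the new defects are small, and $\Area(W)$ has changed by less
than $1+o(1)$. By \eqref{E:GB}, the old and new areas both lie within $o(1)$
of $2\pi\Z$. So the change is $o(1)$, and the new sequence is admissible. The
defects in $N$ have been replaced by at most one. The minimality of $k$ gives
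both assertions.
\end{proof}

\subsection{Moving a Twisted Handle}

\begin{lemma}\label{L:handle}
Let $T$ be a twisted handle with boundary $\beta$ and a skeleton of fixed type
and length $s\to0$. Given level curves of $\beta$ of width $w\to0$, there are
equivariant maps over $T$ which send $\beta$ to these curves and admit a
skeleton of length $O(s+w)$ with boundedly many edges.
\end{lemma}

\begin{proof}
Write $\beta=[a,b]$, with fixed generators such that $a$ is even and $b$ is
odd. Their holonomies $A,B$ move $x$ by $O(s)$. So $x$ is within $O(s)$ of the
axis of $B$. In the upper half-plane we may therefore take
\[
B=\begin{pmatrix}-\mu&0\\0&\mu^{-1}\end{pmatrix},\quad \mu=1+O(s),
\qquad A=(a_{ij})=I+O(s).
\]
Then
\[
\tr[A,B]=2+a_{12}a_{21}(\mu+\mu^{-1})^2 .
\]
Since $\beta$ is hyperbolic, $a_{12}a_{21}>0$. After a diagonal conjugation,
$a_{12}=a_{21}=q=O(s)$. The translation length $\ell$ of $\beta$ is asymptotic
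to $4|q|$, and its fixed points solve
\[
(1+\mu^{-2})a_{22}\,z^2+q(\mu^2-\mu^{-2})\,z-(1+\mu^2)a_{11}=0 .
\]
They tend to $\pm1$. So the axis of $\beta$ crosses the axis of $B$ near $i$,
at an angle tending to $\pi/2$.

Consequently the level $h$ of $\beta$ contains a point $y=ie^\tau$ with
$\cosh\tau\le C\cosh h$. This point is moved $O(s)$ by $B$, and
$O(s+|q|e^{|\tau|})=O(s+w)$ by $A$. Use the skeleton formed by $\beta$ and the
geodesic loops $a,b$ at $y$.
\end{proof}

\subsection{Proof of Theorem B}
If some admissible sequence with $k$ defects has a twisted handle, choose such
a sequence and let $D_1$ be the handle. If not, then by
Proposition~\ref{P:classify} the surface $N$ is planar for every admissible
sequence with $k$ defects, and we choose a sequence in which $D_1$ is a fold.

Let $\beta$ be a boundary curve of $D_1$, with translation length $\ell$.
Choose the sign of its height so that the height increases into $W$, and let
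$h_0$ be the level of $\partial D_1$. Let $s\to0$ bound both
$|\Area(W)-\mathcal A|$ and the total length of the skeleta. Define $h_1>h_0$
by
\[
\ell\sinh h_1=\sqrt s .
\]

For each $n$, let $H\subset[h_0,h_1]$ be the set of levels $h$ for which there
is a structure such that:
\begin{itemize}
\item the subsurfaces $D_i$, and the map on $D_2,\dots,D_k$, are the given
ones;
\item the map has the given orientation on each component of the preimage of
$W$;
\item $\partial D_1$ is mapped to the level $h$.
\end{itemize}
Thus $h_0\in H$. By Stokes' theorem, the area of $W$ in such a structure is
the original area minus
\begin{equation}\label{E:gain}
\nu\,\ell\,(\sinh h-\sinh h_0),
\end{equation}
where $\nu=2$ for a fold and $\nu=1$ for a handle. Every level in $[h_0,h_1]$
has width at most $2\sqrt s$. So $D_1$ can be given a skeleton of length
$O(\sqrt s)$. This is clear for a fold, and it is Lemma~\ref{L:handle} for a
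handle. Hence every choice of levels $h\in H$ gives an admissible sequence.

Choose $h\in H$ with $h>\sup H-1/n$, and apply Proposition~\ref{P:nbhd} to the
resulting sequence. By Proposition~\ref{P:classify}, each component of
$N\setminus D_1$ lies in $W$, so its legs have the same sign. It is planar, by
Lemma~\ref{L:genus} for a handle and by our choice for a fold. It has at least
one leg, since $\beta$ is essential.

Apply Corollary~\ref{C:planar} to each such component, with $p$ at height
$h+\delta$. This shows that
\[
[h,\,h+\delta/2]\cap[h_0,h_1]\subset H .
\]
Since $\delta/2>1/n$ for large $n$, it follows that $h_1\in H$. At the level
$h_1$, the quantity \eqref{E:gain} is at least $\sqrt s-s$. Now
\eqref{E:fill} gives
\[
\mathcal A\le(\mathcal A+s)-(\sqrt s-s)+Cs ,
\]
which is false for small $s>0$. This contradicts (H) and proves
Theorem~B.\qed

\begin{remark}
The hypothesis $w_1\ne0$ was used only to get $k\ge1$. For a representation in
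$\PSL(2,\R)$ satisfying (H), the argument gives $k=0$, that is, a branched
hyperbolic structure. This is Lin's theorem~\cite[Theorem~1.1]{Lin}.
\end{remark}

\section{The Action of the Mapping Class Group on Characters}

In this section $g\ge3$. Let $w\in H^1(S,\Z/2)$ be the class for which $b_g$
is the only odd generator. Put $a=a_1$ and $b=b_1$, and let
\[
E=\{[\rho]\in\X^\eps\mid w_1(\rho)=w,\ \rho(a)\text{ is elliptic}\}.
\]
We show that every typical orbit meets $E$, and then study the twist flows on
$E$.

\subsection{Reduction to the Set $E$}

\begin{prop}\label{P:reduce}
The $\Gamma$-orbit of every typical character meets $E$.
\end{prop}

\begin{proof}
Let $\rho$ be typical. By Theorem~B, some simple curve $\gamma$ has elliptic
holonomy $R$, necessarily of infinite order. Suppose that $\gamma$ is
nonseparating and that its class mod $2$ is not Poincar\'e dual to
$w_1(\rho)$. Then there is a standard presentation in which $a_1=\gamma$ and
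$a_g$ is dual to $w_1(\rho)$, and we are done.

It therefore suffices to produce, from any elliptic $\gamma$, a nonseparating
elliptic curve in a different class mod $2$. We apply this at most twice.

Since $g\ge3$, there are disjoint one-holed tori $T_1,T_2$ in
$S\setminus\gamma$, joined by an arc crossing $\gamma$ once, such that
$\partial T_2$ is not isotopic to $\gamma$. Base all loops at the crossing.
Choose standard generators $u_i,v_i$ of $T_i$ with $v_i$ even. If some $u_i$
is elliptic, we are done. Otherwise each $\rho(u_i^2)$ is hyperbolic, with
attracting and repelling fixed points $u_i^+$ and $u_i^-$.

Put $V_i=\rho(v_iu_i^{2m})$. The band sum $v_1u_1^{2m}v_2u_2^{2m}$ is a
nonseparating simple curve, in a class mod $2$ different from that of
$\gamma$. Its images under the Dehn twists about $\gamma$ have holonomies
$V_1R^jV_2R^{-j}$. It suffices to show that, for large $m$, the trace of
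$V_1R_\theta V_2R_\theta^{-1}$ changes sign as $R_\theta$ runs over the
rotations about the fixed point of $R$.

Use the disk model centered at that point. After rescaling, $V_i$ tends to a
matrix of rank one,
\[
M_i=\begin{pmatrix}\alpha_i&\beta_i\\ \bar\beta_i&\bar\alpha_i\end{pmatrix},
\qquad|\alpha_i|=|\beta_i|=1 .
\]
Its kernel and image are the boundary points $\xi_i=u_i^-$ and
$\xi_i'=\rho(v_i)u_i^+$. They are distinct, by faithfulness, and
$\xi_i'/\xi_i=-\alpha_i^2$. Now
\[
\tr(M_1R_\theta M_2R_\theta^{-1})
=2\operatorname{Re}(\alpha_1\alpha_2)
+2\operatorname{Re}(\beta_1\bar\beta_2e^{-i\theta}).
\]
This changes sign unless $(\xi_1'/\xi_1)(\xi_2'/\xi_2)=1$.

We can avoid this equality by twisting about $\partial T_2$, whose holonomy we
call $Q$. The $j$-th twist replaces the angle $\arg(\xi_2'/\xi_2)$ by the
angle which $\xi_2,\xi_2'$ subtend at $Q^{-j}(0)$. The points $Q^{-j}(0)$ are
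distinct, by faithfulness. If the angle did not depend on $j$, they would all
lie on one circle or line through $\xi_2$ and $\xi_2'$. Then $Q$ would
preserve this circle, and $Q^2$ would fix $u_2^-$. This contradicts
faithfulness.
\end{proof}

\subsection{Vector Fields on $E$}
Let $\mathcal L$ consist of the even loops
\[
a_i^{-1},\ b_i\quad(1<i<g),\qquad
a_g^{-1},\quad(a_gb_g^2)^{-1},\quad\bigl(a_g(b_ga_g)^2\bigr)^{-1}.
\]
Each is the image of some $a_i^{-1}$ or $b_i$ under Dehn twists in the $i$-th
handle. For $\eta\in\mathcal L$, the curve $b\eta$ is simple. It meets $a$
once and $ab$ once, and one resolution of the second crossing is $a\eta^{-1}$.

Consider the field $X_a$ on $E$ and, for $\eta\in\mathcal L\cup\{1\}$, the
field $X_{b\eta}$ on the part of $E$ where $b\eta$ is elliptic. Call these the
\emph{basic fields}. Let $\V$ be the sheaf of vector fields on $E$ which they
generate under brackets, linear combinations with analytic coefficients, and
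transport by the $a$-circle action.

Let $E^*\subset E$ be the set where $\rho(a)$ and $\rho(b)$ generate a
non-elementary group. For $\eta\in\mathcal L$ put
\[
O_\eta=\bigl\{[\rho]\in E^*\ \big|\
\tr\bigl((\rho([a,b])-I)\,\rho(\eta)^{-1}\bigr)\ne0\bigr\}.
\]

\begin{lemma}\label{L:span}
\begin{enumerate}
\item On $O_\eta$, the field $X_\eta$ belongs to $\V$.
\item The fields of $\V$ and the fields $X_\eta$, $\eta\in\mathcal L$, span
the tangent space at each point of $E^*$ where $b_g$ and $b_ga_g$ are not both
reflections.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $A=\rho(a)$ and $B=\rho(b)$. The $a$-circle action replaces $B$ by
$B(\cos\theta\,I+\sin\theta\,J)$ and fixes the other generators. Here $J$ is
the traceless part of $A$, normalized by $J^2=-I$. So $\tr(b\eta)$ becomes
\begin{equation}\label{E:sine}
\cos\theta\,\tr\bigl(B\rho(\eta)\bigr)
+\sin\theta\,\tr\bigl(BJ\rho(\eta)\bigr).
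\end{equation}
This vanishes for some $\theta$, so $b\eta$ is elliptic on an open arc of
every circle. Transporting $X_{b\eta}$ back along the circle shows that, near
any point of $E$, the sheaf $\V$ contains the Hamiltonian field of
\eqref{E:sine} for all $\theta$ in an interval. Hence it contains those of
$\tr(b\eta)$ and $\tr(ba\eta)$. For $\eta=1$ these functions are $\tr b$ and
$\tr(ab)$. By the bracket formula, $\V$ also contains the Hamiltonian field of
$\tr(a\eta^{-1})$.

On $E^*$, the functions $\tr a$, $\tr b$ and $\tr(ab)$ are local coordinates
for the conjugacy class of $(A,B)$. The matrices $B$, $BA$, $A^{-1}$ and $I$
form a basis of the $2\times2$ matrices. So, given $A$ and $B$, the functions
\[
\tr(b\eta),\quad\tr(ba\eta),\quad\tr(a\eta^{-1}),\quad\tr\eta
\]
are linear coordinates of the matrix $\rho(\eta)$. The first three are local
coordinates on $\SL(2,\R)$ unless $\rho(\eta)^{-1}$ lies in the span of $B$,
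$BA$ and $A^{-1}$. That span is the orthogonal complement of $[A,B]-I$ for the
trace form. This proves (1).

For (2), consider a tangent vector annihilated by the differentials of all
these traces. After adding an infinitesimal conjugation, it fixes $A$ and $B$
to first order. It then fixes $\rho(\eta)$ for all $\eta\in\mathcal L$. So it
fixes all generators except possibly $b_g$, and it fixes $b_g^2$ and
$(b_ga_g)^2$. Squaring is a local diffeomorphism at a matrix of nonzero trace.
Hence the vector also fixes $b_g$, and it is zero.
\end{proof}

\begin{lemma}\label{L:wall}
Each $O_\eta$ has full measure in $E$. The orbit of each typical point of $E$
meets $\bigcap_{\eta\in\mathcal L}O_\eta$.
\end{lemma}

\begin{proof}
Let $\rho$ be typical, let $\eta$ lie in the $i$-th handle, and put
$Q=\rho([a_i,b_i])$. Twisting $j$ times about the boundary of that handle
conjugates its generators by $Q^j$ and fixes the others. The function defining
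$O_\eta$ becomes $c_0+c_+\lambda^{2j}+c_-\lambda^{-2j}$, where $\lambda$ is an
eigenvalue of $Q$. It is not a root of unity.

In an eigenbasis of $Q$, each of $c_\pm$ is the product of an off-diagonal
entry of $\rho([a,b])$ and one of $\rho(\eta)^{-1}$. These entries are
nonzero, because neither $[a,b]$ nor $\eta$ commutes with $[a_i,b_i]$ when
$g\ge3$. So the function vanishes for at most two values of $j$. Treating the
handles one at a time gives the second assertion.

The same computation along the twist flow shows that the function is not
locally zero near a typical point. It is analytic, so the first assertion
follows from Lemma~\ref{L:typical}.
\end{proof}

\subsection{The Commutator of a Twisted Pair}

\begin{lemma}\label{L:fiber}
For $K\in\SL(2,\R)$ with $K\ne I$, the set of $(A,B)\in G_0\times G_1$ with
$[A,B]=K$ is nonempty and connected.
\end{lemma}

\begin{proof}
Lift $B$ to a matrix of determinant $-1$. The equation reads $ABA^{-1}=KB$.
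Two matrices of determinant $-1$ are conjugate under $\SL(2,\R)$ exactly when
their traces agree. The conjugating elements of $G_0$ then form a coset of a
one-parameter group. So our set is a bundle with fiber $\R$ over
\[
\{B\mid\det B=-1,\ \tr((K-I)B)=0\}/\pm1 .
\]
The quadratic form $\det$ has signature $(2,2)$. On a hyperplane it has
signature $(2,1)$ or $(1,2)$, or it is degenerate of signature $(1,1)$. In
each case the level set $\det=-1$ is nonempty and connected up to sign.
\end{proof}

Let $E^{**}\subset E^*$ be the open set where $[\rho(a_g),\rho(b_g)]\ne I$ and
where $b_g$ and $b_ga_g$ are not both reflections. It contains all typical
points of $E$.

\begin{cor}\label{C:connected}
The set $E^{**}$ is nonempty and connected.
\end{cor}

\begin{proof}
Consider the tuples $(A_1,B_1,\dots,A_{g-1},B_{g-1})\in G_0^{2g-2}$ with $A_1$
elliptic. They form a connected manifold. Remove those for which
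$\langle A_1,B_1\rangle$ is elementary, and then those for which
$\prod_{i<g}[A_i,B_i]=\eps I$. Both sets have codimension at least two, so the
remainder is connected.

The representations with $w_1=w$ and $w_2=\eps$ lying over this remainder map
onto it by a submersion with connected fibers, by Lemma~\ref{L:fiber}. So they
form a connected manifold. On it, the projection to $(A_g,B_g)$ is a
submersion, since $A_1$ and $B_1$ do not commute. Hence the condition that
$B_g$ and $B_gA_g$ are both reflections has codimension two.
\end{proof}

\subsection{Ergodicity}
Let $F$ be a bounded $\Gamma$-invariant measurable function on $\X^\eps$. By
\S\ref{SS:flows}, the basic fields annihilate $F$ as a distribution. So every
field of $\V$ does.

Let $\eta\in\mathcal L$. By Lemma~\ref{L:span}(1), $X_\eta F=0$ on $O_\eta$.
The curve $\eta$ is isotopic to a boundary curve of a regular neighborhood of
$a\cup b\cup\eta$. Its twist flow therefore preserves the conjugacy class of
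$\rho$ on $\langle a,b,\eta\rangle$, and so it preserves $E^*$ and $O_\eta$.
Since $O_\eta$ has full measure, $F$ is invariant under this flow on $E^*$.
Thus $X_\eta F=0$ on all of $E^*$.

By Lemma~\ref{L:span}(2), $dF=0$ on $E^{**}$. By Corollary~\ref{C:connected},
$F$ is almost everywhere constant on $E$. By Lemma~\ref{L:typical} and
Proposition~\ref{P:reduce}, it is almost everywhere constant on $\X^\eps$.
This proves the first part of Theorem~A.

\subsection{Dense Orbits}
Let $[\rho]$ be typical, and let $Y$ be the closure of its orbit. By
Proposition~\ref{P:reduce} and Lemma~\ref{L:wall}, we may assume that $[\rho]$
lies in every $O_\eta$. By Lemma~\ref{L:span}, the fields of $\V$ then span
the tangent space at $[\rho]$.

Let $Y'$ be the closure in $E$ of the set of points of $Y\cap E$ where $a$ has
infinite order. It contains $[\rho]$, and it is a union of $a$-circles by
\S\ref{SS:flows}. We claim that it is also invariant under the local flow of
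each basic field $X_c$, where $c=b\eta$.

The function \eqref{E:sine} is nonconstant on every $a$-circle, because a
matrix of $\operatorname{SU}(1,1)$ has nonzero diagonal entries. So, in the
part of $Y'$ where $c$ is elliptic, the points where $c$ has infinite order
are dense. The $c$-circle through such a point lies in $Y$. For the same
reason as before, $\tr a$ is nonconstant on that circle. Hence the part of the
circle in $E$ lies in $Y'$. The claim follows by continuity.

Thus $Y'$ contains the orbit of $[\rho]$ under the local flows of the basic
fields. By Sussmann's theorem~\cite{Sussmann}, the orbits of a family of local
flows are immersed submanifolds. All fields of $\V$ are tangent to them, so
the orbit of $[\rho]$ is open. Therefore $Y$ is a closed invariant set of
positive measure. By ergodicity its complement is an open null set, and
$Y=\X^\eps$. This completes the proof of Theorem~A.\qed

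\end{document}
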